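# Records of stationary sequences, fixed points of queues and corners of limit shapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a stationary ergodic sequence of inter-arrival times from which i.i.d. service times are subtracted. When the differences have positive mean, their record graph is a two-ended tree, and the marks on its bi-infinite path are the idle times of a queue. Adding these marks to the service times defines the departure map. Mairesse and Prabhakar conjectured in 2003 that this map has an ergodic fixed point for every admissible mean. We prove the conjecture for all non-constant service times with a finite moment of order larger than two. We deduce it from the differentiability of the shape function of planar last-passage percolation, which we prove for all such weights. The same method applies to first-passage percolation with a continuous weight distribution that has an exponential moment. Its limit shape has a $C^1$ boundary in the plane, and it is not a polytope in any dimension.

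**Keywords:** record graph, fixed points of queues, last-passage percolation, first-passage percolation, limit shape.

## 1. Introduction

Consider a stationary sequence $X=(X_n)_{n\in\mathbb Z}$, and send each integer $i$ to the first $j>i$ such that $X_i+\dots+X_{j-1}\ge0$. This navigation rule is the record map studied by Roy Choudhury [20]; see also [5]. If $X$ is ergodic with positive mean, the graph of the rule is a two-ended tree. In [20], the vertices of its bi-infinite path carry a mark called the type, which is a form of Loynes' construction. One of the questions raised there concerns maps that are tied to the record structure and preserve the law of the trajectory.

Queueing theory provides such a map, together with an old problem about it. Write $X_n=A_n-\sigma_n$, where the inter-arrival times $A_n$ are stationary and the service times $\sigma_n$ are i.i.d. and independent of $A$. The types are then the idle times of the server. Adding them to the service times gives the inter-departure times. Iterating this *departure map* produces planar last-passage percolation. We address the following questions.

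1. Does the departure map preserve an ergodic law of mean $\alpha$, for every $\alpha>\mathbb E[\sigma_0]$?
2. Can the shape function of planar last-passage percolation with i.i.d. weights have a corner?
3. Can the limit shape of first-passage percolation with i.i.d. weights have a corner?

We start with the second question. The shape function is differentiable in the whole open quadrant whenever the weights are non-negative, non-constant and have a finite moment of some order $p>2$ (Theorem 2). Atoms are allowed.

Under the same assumption on the service times, the answer to the first question is positive (Theorem 7). Hence, at every load, the output of a long series of identical queues converges to a law that depends on the ergodic input only through its mean.

For the third question, we take a continuous weight distribution with an exponential moment. We show that the limit shape has no vertex, in any dimension $d\ge2$ (Theorem 8). So it is never a polytope, and in the plane its boundary is $C^1$.

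The proofs rest on one observation. Measure paths against a plane that supports the shape at a supposed corner. On large scales, sideways motion then has a linear price. We show that a path confined to a strip of width $L$ already pays this price up to $o(L)$, *however long the path is* (Lemma 4). It follows that widening a strip by a factor $K$ extends by a factor at most $4K$ the time during which it can be travelled cheaply. This contradicts the polynomial rate of convergence to the shape.

For exponential service times, the first question is answered by Burke's theorem [7]. The link between queues in series and last-passage percolation was developed in [11] and [4]. Mairesse and Prabhakar [15] proved that ergodic fixed points exist for an unbounded set of means, and they conjectured that every mean occurs. Prabhakar [19] showed that a fixed point is attractive when it exists. Georgiou, Rassoul-Agha and Seppäläinen [10] constructed Busemann limits under a differentiability hypothesis, which Theorem 2 removes.

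Differentiability of limit shapes is a long-standing problem; see [3]. It can fail for stationary weights [12]. For i.i.d. weights, it is known in exactly solvable models and at the edge of a flat piece [2]. Non-polygonal shapes were obtained in [8], and shapes with many sides in [9]. Bakhtin and Dow [6] proved differentiability for models in continuous space. We also recall a 2026 preprint of OpenAI announcing differentiability for planar first-passage percolation with Gamma weights. We mention it from memory, have not compared the methods, and do not use it. Two of our auxiliary steps are standard: the skeleton count in Lemma 3 follows Alexander [1], and the perturbation in Lemma 11 is in the spirit of the variance bounds of [18]. To our knowledge, Theorems 2, 7 and 8 are new.

In Section 2, we fix the notation and state the results that we use. In Section 3, we prove differentiability for last-passage percolation. In Section 4, we construct the fixed points. In Section 5, we treat first-passage percolation.

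## 2. Preliminaries

In this section, we define the departure map and the last-passage model. Throughout, $C$ is a finite constant that may change from line to line.

### 2.1 Types and the departure map

Let $\sigma=(\sigma_n)_{n\in\mathbb Z}$ be i.i.d. and non-negative. Let $A$ be a non-negative stationary ergodic sequence, independent of $\sigma$, with mean $\alpha\in(\mathbb E[\sigma_0],\infty)$. Put $X=A-\sigma$ and
$$
I_n=\Big(\inf_{m<n}\sum_{l=m}^{n-1}X_l\Big)^+,\qquad W_n=\sup_{m\le n}\sum_{l=m}^{n-1}(-X_l).
$$
The variable $I_n$ is the positive part of the type of $n$ in the sense of [20], and $W_n$ is the waiting time of customer $n$. By Loynes' theorem [14], $W$ is the only finite solution of
$$
W_{n+1}=(W_n-X_n)^+ \tag{2.1}
$$
that is jointly stationary with $X$. The inter-departure times are
$$
D_n=\sigma_{n+1}+I_{n+1}=\sigma_{n+1}+(X_n-W_n)^+. \tag{2.2}
$$
The **departure map** $\Phi$ sends the law of $A$ to the law of $D$.

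### 2.2 Last-passage percolation

Let $(\omega_v)_{v\in\mathbb Z^2}$ be i.i.d. We assume:

**(H)** $\omega_0$ is non-negative and non-constant, and $\mathbb E[\omega_0^p]<\infty$ for some $p>2$.

In Sections 2–4, a path takes steps $e_1$ and $e_2$. Its weight is the sum of $\omega$ over all its vertices except the last one. For $u\le v$, let $G(u,v)$ be the largest weight of a path from $u$ to $v$. We use two results of Martin.

**(L1)** [17] For $x\in\mathbb R_+^2$, the limit $g(x)=\lim_n G(0,\lfloor nx\rfloor)/n$ exists a.s. and in $L^1$. The **shape function** $g$ is finite, concave, symmetric, homogeneous of degree one and continuous. Moreover,
$$
g(1,s)=\mathbb E[\omega_0]+2\sqrt{s\operatorname{Var}\omega_0}+o(\sqrt s)\quad\text{as }s\downarrow0 .
$$

**(L2)** [16] For non-negative i.i.d. weights $\zeta_v$, the expected largest weight of an $n$-step path from $0$ is at most $Cn\int_0^\infty\mathbb P[\zeta_0>s]^{1/2}ds$, with $C$ universal.

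Superadditivity gives $\mathbb E[G(0,v)]\le g(v)$. Following a fixed path gives $g(x)\ge(x_1+x_2)\mathbb E[\omega_0]$.

Put $\delta=\min\{1/4,(p-2)/16\}$. Given $n$, let $G_n$ denote the passage times for the truncated weights $\omega_v\wedge n^{1/8}$.

**Lemma 1.**

1. *The expected largest weight of a $k$-step path from $0$, for the weights $(\omega_v-n^{1/8})^+$, is at most $Ckn^{-\delta}$.*
2. *If $v$ is at most $n$ steps from $u$, then $\mathbb P\big[|G_n(u,v)-\mathbb E[G_n(u,v)]|\ge n^{3/4}\big]\le2e^{-2n^{1/4}}$.*
3. *We have $\mathbb E\big[\max_{v\ge0,\ v_1+v_2\le n}(G(0,v)-g(v))\big]\le Cn^{1-\delta}$.*

*Proof.* Part 1 follows from (L2) and Markov's inequality. A path uses one vertex of each antidiagonal. So $G_n(u,v)$ is a function of at most $n$ independent antidiagonals, each of which can change it by at most $n^{1/8}$. Part 2 is then the bounded differences inequality. For part 3, bound $G$ by $G_n$ plus the quantity in part 1. Then apply part 2 to the at most $(n+1)^2$ points $v$, using $\mathbb E[G_n(0,v)]\le g(v)$ and $G_n(0,v)\le n^{9/8}$. ∎

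## 3. Differentiability of the last-passage shape

In this section, we assume that $g$ has a corner and estimate the probability that a strip can be crossed cheaply. We first show that it is close to $1$ for suitable strips, and then that it is small for the same strips.

**Theorem 2.** *Under (H), the shape function $g$ is continuously differentiable on $(0,\infty)^2$.*

We prove four lemmas before proving the theorem.

### 3.1 The cost of a path

**Notation.** Suppose that $g$ is not differentiable at $\xi\in(0,\infty)^2$, where $\xi_1+\xi_2=1$. Define the *time* $t(v)=v_1+v_2$ and the *position* $y(v)=v_1-\xi_1t(v)$. Then $v=t(v)\xi+y(v)(1,-1)$.

The concave function $\varphi(s)=g(\xi+s(1,-1))$ has distinct one-sided derivatives at $0$. After multiplying the weights by a constant, we may write them as $\varphi'(0\pm)=m\mp1$. Put $\ell(v)=\varphi(0)t(v)+my(v)$. By concavity,
$$
g(v)\le\ell(v)-|y(v)|\quad(v\ge0),\qquad(\ell-g)(\xi+s(1,-1))=|s|+o(s). \tag{3.1}
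$$

For a path $\gamma$ from $u$ to $v$, put $\Delta y(\gamma)=y(v-u)$ and define its **cost**
$$
c(\gamma)=\ell(v-u)-\text{weight}(\gamma).
$$
Costs add under concatenation. Each step changes $y$ by at most $1$ and costs at most $C_0=\varphi(0)+|m|$. The least cost from $u$ to $v$ is $c(u,v)=\ell(v-u)-G(u,v)$. By (3.1),
$$
\mathbb E[c(u,v)]\ge|y(v-u)|. \tag{3.2}
$$

For $x\in\mathbb R$ and $L>0$, let $\mathsf S(x,L)=\{v:|y(v)-x|\le L\}$. A path is a **cheap crossing** of this strip if it stays in the strip and costs at most $L/4$. Put
$$
Q(L,n)=\sup_{x\in\mathbb R}\mathbb P\big[\mathsf S(x,L)\text{ has a cheap crossing from time }0\text{ to time }n\big].
$$
By translation invariance, the same bound applies between any two times that differ by $n$. Fix $Q_0=10^{-4}$.

### 3.2 Existence of cheap crossings

**Lemma 3.** *With probability tending to $1$ as $n\to\infty$, some $n$-step path from $0$ stays in $\mathsf S(0,Cn^{1-\delta})$ and costs at most $Cn^{1-\delta}$.*

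*Proof.* Let $c_n\ge c$ be the cost computed with the truncated weights. Put
$$
\beta=\min\{\mathbb E[c_n(0,v)]:v\ge0,\ t(v)=n\}.
$$

*Step 1: $\beta\le Cn^{1-\delta}$.* Fix a large $n$, and let $Z_M$ be the least truncated cost of an $Mn$-step path from $0$. There are $(n+1)^M$ possibilities for the vertices $v_i$ that such a path visits at the times $in$. For each of them, $\sum_ic_n(v_i,v_{i+1})$ has mean at least $M\beta$. The bounded differences inequality gives
$$
\mathbb P[Z_M\le M(\beta-n^{3/4})]\le(n+1)^Me^{-2Mn^{1/4}},
$$
which tends to $0$ as $M\to\infty$. Since $Z_M/M$ is bounded, $\liminf_M\mathbb E[Z_M]/M\ge\beta-n^{3/4}$.

On the other hand, $\ell(\xi)=g(\xi)$. By (L1), the expected untruncated cost of reaching time $Mn$ next to $Mn\xi$ is $o(M)$. Lemma 1(1) then gives $\mathbb E[Z_M]\le o(M)+CMn^{1-\delta}$. Step 1 follows.

*Step 2: confinement.* Let $v$ attain the minimum $\beta$. By Lemma 1(2), with probability tending to $1$, every $c_n(u,u')$ with $0\le u\le u'\le v$ is within $n^{3/4}$ of its mean. Take a path from $0$ to $v$ of least truncated cost. Its cost is at most $\beta+n^{3/4}$. By (3.2), each of its vertices $u$ satisfies
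$$
\beta+n^{3/4}\ge c_n(0,u)+c_n(u,v)\ge|y(u)|-2n^{3/4}.
$$
This completes the proof. ∎

### 3.3 Paths confined to a strip

The next lemma is the key step. It puts no restriction on the length of the path.

**Lemma 4.** *Let $\varepsilon>0$. With probability tending to $1$ as $L\to\infty$, uniformly in $x$, every path $\gamma$ in $\mathsf S(x,L)$ that starts or ends at time $0$ satisfies*
$$
c(\gamma)\ge|\Delta y(\gamma)|-\varepsilon L .
$$

*Proof.* *Step 1: paths from the origin.* Put $c^+=c-\Delta y$. Call a path *profitable* if it starts at $0$, stays in $\mathsf S(0,L)$ and has $c^+<-\varepsilon L$. Let $\pi_L$ be the probability that a profitable path exists. We show that $\pi_L\to0$. The proof for $c+\Delta y$ is the same, with left and right exchanged.

Fix $\eta>0$. There is a vector $z\in\mathbb Z_+^2$ such that
$$
y(z)>0,\qquad\mathbb E[c^+(0,z)]\le\eta\,y(z). \tag{3.3}
$$
Indeed, by (3.1) and (L1), we can take a large multiple of a rational direction $\xi+s(1,-1)$ with $s>0$ small. We keep $z$ fixed and take $L>t(z)$.

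Choose $N=N(L)$ so that a profitable path with at most $N$ steps exists with probability at least $\pi_L/2$. If one exists, let $q$ be the endpoint of a shortest one, with ties broken by a fixed order. Otherwise put $q=0$. Thus $q$ depends only on the weights in $\mathsf S(0,L)$. For $v\ne0$, the event $\{q=v\}$ depends only on weights at times before $t(v)$.

For $v\in\mathsf S(0,L)$, let $k(v)$ be the least $k$ such that $y(v+kz)\ge3L$, and put
$$
H(v)=\sum_{i=0}^{k(v)-1}c^+\big(v+iz,\,v+(i+1)z\big).
$$
Since $k(v)y(z)\le5L$, we have $\mathbb E[H(v)]\le5\eta L$. The variable $H(v)$ uses only weights at times at least $t(v)$. So for $v\ne0$ it is independent of $\{q=v\}$. For $v=0$, the $L^1$ law of large numbers gives $\mathbb E[H(0)^+]\le5\eta L+o(L)$. Hence the variable $U=-\varepsilon L\mathbf 1\{q\ne0\}+H(q)$ satisfies
$$
\mathbb E[U]\le-\tfrac12\varepsilon\pi_LL+10\eta L+o(L). \tag{3.4}
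$$
Put $w_0=0$ and $w_1=q+k(q)z$. Then $c^+(0,w_1)\le U$.

Now iterate. Given $w_i$, apply the same construction to the weights translated by $w_i$. This gives a point $w_{i+1}$ and a variable $U_{i+1}$ such that
$$
c^+(w_i,w_{i+1})\le U_{i+1},\qquad y(w_{i+1})\ge y(w_i)+3L .
$$
The points $w_1,\dots,w_i$ are determined by the weights in the strips inspected so far, and these strips lie in $\{y\le y(w_i)-2L\}$. The variable $U_{i+1}$ uses only weights in $\{y\ge y(w_i)-L-t(z)\}$. The two regions are disjoint, so $U_{i+1}$ has the law of $U$. Therefore
$$
\mathbb E[c^+(0,w_M)]\le M\,\mathbb E[U].
$$

We have $t(w_M)\le MN'$ for a deterministic $N'$ that does not depend on $M$. By (3.1), $c^+(0,v)\ge g(v)-G(0,v)$ for every $v\ge0$. So Lemma 1(3) gives $\mathbb E[c^+(0,w_M)]\ge-o(M)$. Letting $M\to\infty$ shows that $\mathbb E[U]\ge0$. By (3.4), $\limsup_L\pi_L\le20\eta/\varepsilon$. Since $\eta$ is arbitrary, $\pi_L\to0$.

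*Step 2: paths that start at time $0$.* We may assume $\varepsilon\le1$. Put $h=\lceil\varepsilon L/(4C_0+4)\rceil$. A vertex at time $-h$ reaches $h+1$ consecutive vertices at time $0$. So a bounded number of vertices $u_j$ at time $-h$ reach all the vertices of $\mathsf S(x,L)$ at time $0$.

Let $\gamma$ start at time $0$ and violate the inequality. Extend it backwards to one of the $u_j$. For large $L$, the extended path stays in $\mathsf S(y(u_j),3L)$, and its cost is less than $|\Delta y|-\varepsilon L/2$. Step 1, applied at each $u_j$, shows that this has probability tending to $0$.

*Step 3: paths that end at time $0$.* Let $\gamma=(v_0,\dots,v_k)$ end at time $0$. The path $(-v_{k-1},\dots,-v_0,-v_0+e_1)$ starts at time $1$ and stays in $\mathsf S(-x,L+1)$. For the reflected weights $\omega_{-v}$, it has the same weight as $\gamma$. Its cost and its $\Delta y$ differ from those of $\gamma$ by bounded amounts. So Step 2 applies. ∎

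### 3.4 Change of scale

**Lemma 5.** *For every sufficiently large $L$, there is an $n$ such that $Q(L,n)\le Q_0$.*

*Proof.* Since $\omega_0$ is non-constant, there is $a<\mathbb E[\omega_0]\le\varphi(0)$ with $\mathbb P[\omega_0\le a]>0$. Choose an integer $r$ such that $(\varphi(0)-a)r-2|m|L\ge L$. Call a block of $r$ consecutive times *low* if all the weights of $\mathsf S(x,L)$ at these times are at most $a$. A path in the strip pays at least $L$ to traverse a low block.

Disjoint blocks are low independently, each with probability at least $\mathbb P[\omega_0\le a]^{r(2L+1)}$. So, for large $n$, a low block occurs in $[0,n)$ with probability at least $1-Q_0/2$.

Apply Lemma 4 with $\varepsilon=1/4$ at the times $0$ and $n$. For large $L$, both conclusions hold with probability at least $1-Q_0/2$, whatever $n$ is. The parts of a crossing before and after the low block then cost at least $-L/4$ each. The crossing costs at least $L/2$, so it is not cheap. ∎

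**Lemma 6.** *For every integer $K\ge1$ there is $L_K$ such that, for all $L\ge L_K$ and all $n$,*
$$
Q(L,n)\le Q_0\quad\Longrightarrow\quad Q(KL,4Kn)\le Q_0 .
$$

*Proof.* Put $M=4K$ and $\Lambda=L/(100M)$, and fix $x$. Let $\mathcal E$ be the event that every path in $\mathsf S(x,KL)$ that starts or ends at one of the times $0,n,\dots,Mn$ costs at least $|\Delta y|-\Lambda$. By Lemma 4, $\mathbb P[\mathcal E^c]\le Q_0/2$ for $L\ge L_K$, where $L_K$ does not depend on $n$ or $x$.

Call $(i,j)$ *open* if $\mathsf S(x+jL,L)$ has a cheap crossing from time $in$ to time $(i+1)n$.

*Step 1: a cheap crossing meets many open pairs.* Suppose that $\mathcal E$ holds and that $\gamma$ is a cheap crossing of $\mathsf S(x,KL)$ from time $0$ to time $Mn$. Cut it at the times $in$ into pieces $\gamma_0,\dots,\gamma_{M-1}$. Let $y_i$ be the starting position of $\gamma_i$, and let $j_i$ be an integer nearest to $(y_i-x)/L$.

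Suppose that $(i,j_i)$ is not open. We claim that $c(\gamma_i)>L/4$. If $\gamma_i$ stays in $\mathsf S(x+j_iL,L)$, this holds by definition. Otherwise $\gamma_i$ has a vertex whose position is at distance more than $L/2$ from $y_i$. Cutting $\gamma_i$ there and using $\mathcal E$ on both parts gives $c(\gamma_i)\ge L/2-2\Lambda>L/4$.

Every piece costs at least $-\Lambda$, and the total cost is at most $KL/4$. Hence at most $K$ of the pairs $(i,j_i)$ are not open.

*Step 2: counting.* On $\mathcal E$ we also have $\sum_i|y_{i+1}-y_i|\le KL/4+M\Lambda$. Since $|j_0|\le K$, it follows that
$$
|j_0|+\sum_{i=0}^{M-2}|j_{i+1}-j_i|\le2M .
$$
The number of integer sequences with this property is at most $2^{2M}\big(\sum_{j\in\mathbb Z}2^{-|j|}\big)^M=12^M$.

For a fixed sequence, the events that $(i,j_i)$ is open are independent, since they involve disjoint times. Each has probability at most $Q_0$. So at least $3M/4$ of them occur with probability at most $2^MQ_0^{3M/4}$. Altogether, a cheap crossing exists with probability at most
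$$
Q_0/2+\big(24\,Q_0^{3/4}\big)^M\le Q_0 .
$$
∎

*Proof of Theorem 2.* Suppose that $g$ has a corner, as above. Choose an integer $K$ with $(4K)^{1-\delta}<K$. By Lemma 5, there are $L\ge L_K$ and $n$ with $Q(L,n)\le Q_0$. By Lemma 6,
$$
Q\big(K^jL,(4K)^jn\big)\le Q_0\qquad\text{for all }j\ge0 .
$$
But $((4K)^jn)^{1-\delta}/(K^jL)\to0$. So Lemma 3 shows that these probabilities tend to $1$, which is a contradiction.

Thus $g$ is differentiable on $(0,\infty)^2$. A differentiable concave function is continuously differentiable. ∎

## 4. Fixed points of the departure map

In this section, we deduce the conjecture of Mairesse and Prabhakar from Theorem 2. We use two known results, both valid under (H).

**(Q1)** [10] Suppose that $g$ is differentiable on $(0,\infty)^2$, and let $\xi\in(0,\infty)^2$. Almost surely, for all $u,v$ and all sequences with $v_k/k\to\xi$, the limit $B(u,v)=\lim_k(G(u,v_k)-G(v,v_k))$ exists and does not depend on the sequence. It is integrable, and $\mathbb E[B(0,e_i)]=\partial_ig(\xi)$.

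**(Q2)** [15, 19] If $\Phi$ has an ergodic fixed point of mean $\alpha$, then it is the only one. Moreover, $\Phi^k(\nu)$ converges weakly to it for every stationary ergodic law $\nu$ of mean $\alpha$.

**Theorem 7.** *Suppose that the service time $\sigma_0$ satisfies (H). For every $\alpha>\mathbb E[\sigma_0]$, the departure map has a unique ergodic fixed point of mean $\alpha$. This fixed point is the weak limit of $\Phi^k(\nu)$ for every stationary ergodic law $\nu$ of mean $\alpha$.*

*Proof.* By (Q2), it is enough to prove existence. Take weights $\omega_v$ with the law of $\sigma_0$.

*Step 1: choice of a direction.* By Theorem 2, the concave function $s\mapsto g(s,1)$ has a continuous derivative. By (L1), this derivative tends to $\infty$ as $s\downarrow0$. It tends to $\mathbb E[\sigma_0]$ as $s\to\infty$, because $g(s,1)/s=g(1,1/s)$. So there is $\xi=(s,1)$ with $\partial_1g(\xi)=\alpha$.

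*Step 2: construction.* Let $\tilde G(u,v)$ be the last-passage time that counts the last vertex and not the first. By Theorem 2 and (Q1), applied to the reflected weights, the limits
$$
\tilde B(u,v)=\lim_k\big(\tilde G(-v_k,v)-\tilde G(-v_k,u)\big),\qquad v_k/k\to\xi,
$$
exist. They are translation-covariant functions of $\omega$. Put $\sigma_n=\omega_{(n,0)}$ and
$$
A_n=\tilde B\big((n,-1),(n+1,-1)\big),\qquad D_n=\tilde B\big((n,0),(n+1,0)\big),\qquad W_n=\tilde B\big((n,-1),(n,0)\big)-\sigma_n .
$$
These sequences are jointly stationary and ergodic, as factors of an i.i.d. field. The sequence $A$ is non-negative with mean $\alpha$. It depends only on the rows below $0$, so it is independent of $\sigma$.

*Step 3: verification.* For $u$ far to the south-west,
$$
\tilde G(u,(n+1,0))=\sigma_{n+1}+\max\big\{\tilde G(u,(n,0)),\ \tilde G(u,(n+1,-1))\big\}.
$$
Subtract $\tilde G(u,(n+1,-1))$ and pass to the limit. This gives (2.1) with $X=A-\sigma$, so $W$ is Loynes' solution. Subtracting $\tilde G(u,(n,0))$ instead gives (2.2). Hence $D$ is the departure sequence of $A$. Finally, $D$ is obtained from $A$ by translating the weights vertically, so the two sequences have the same law. ∎

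**Remark.** The conjecture in [15] is stated under the condition $\int_0^\infty\mathbb P[\sigma_0>s]^{1/2}ds<\infty$, which is slightly weaker than (H). We do not cover the laws that satisfy this condition but have no moment of order larger than two.

## 5. First-passage percolation

In this section, we adapt the argument to undirected paths in $\mathbb Z^d$. Such paths can move backwards in time. To compensate, we work only with crossings of polynomial length.

Let $d\ge2$. Give the edges of $\mathbb Z^d$ non-negative i.i.d. weights $\tau_e$ with a continuous distribution function $F$, and assume $\mathbb E[e^{\lambda\tau_e}]<\infty$ for some $\lambda>0$. Let $T(\gamma)$ be the weight of a nearest-neighbour path, and let $T(u,v)$ be its infimum over the paths from $u$ to $v$. The time constant $\mu$ is a norm, and its unit ball is the **limit shape**.

The results of Kesten [13] and Alexander [1] (see [3, Chapter 3]) give constants $C,c_1>0$ such that, for $\|v\|\ge2$ and $0\le s\le c_1\|v\|$,
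$$
\mathbb P\big[|T(0,v)-\mathbb E[T(0,v)]|\ge s\|v\|^{1/2}\big]\le Ce^{-c_1s},\qquad0\le\mathbb E[T(0,v)]-\mu(v)\le C\|v\|^{1/2}\log\|v\| .
$$
Use these bounds when $\|v\|\ge R^{1/2}$, and use a fixed path otherwise. For every $b$ and all large $R$, this gives
$$
\mathbb P\Big[\max_{\|v\|\le R}|T(0,v)-\mu(v)|>R^{2/3}\Big]\le R^{-b}. \tag{5.1}
$$

A point $\xi$ with $\mu(\xi)=1$ is a **vertex** if the convex set $\Sigma$ of linear forms $\ell$ with $\ell\le\mu$ and $\ell(\xi)=1$ has dimension $d-1$. In the plane, a vertex is a point with more than one supporting line.

**Theorem 8.** *The limit shape has no vertex. In particular, it is not a polytope, and for $d=2$ its boundary is a $C^1$ curve.*

### 5.1 Costs and crossings

**Notation.** Suppose that $\xi$ is a vertex. Choose a form $t$ in the relative interior of $\Sigma$, and a linear map $y:\mathbb R^d\to\mathbb R^{d-1}$ with kernel $\mathbb R\xi$. Then
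$$
\Sigma=\{t+\langle a,y\rangle:a\in\Sigma'\},
$$
where $\Sigma'$ is a compact convex neighbourhood of $0$. Rescale $y$ so that $\Sigma'$ contains all the vectors $\pm e_i$. Let $\mathcal A$ be the set of the $2(d-1)$ boundary points of $\Sigma'$ that lie on the coordinate axes. Write $|\cdot|$ for the supremum norm on $\mathbb R^{d-1}$. Then
$$
\mu(v)-t(v)\ge\max_{a\in\mathcal A}\langle a,y(v)\rangle\ge|y(v)| . \tag{5.2}
$$
If $t(v)\ge0$, the triangle inequality also gives $\mu(v)-t(v)\le C|y(v)|$.

A path from $u$ to $v$ has cost $c(\gamma)=T(\gamma)-t(v-u)$. The strips $\mathsf S(x,L)$ are defined as before, with $x\in\mathbb R^{d-1}$. Put $r_0=\max_i|t(e_i)|$.

For $n>r_0$, a *crossing of $[s,s+n)$* is a path contained in $\{s\le t<s+n\}$ whose first vertex has $t<s+r_0$ and whose last vertex has $t\ge s+n-r_0$. It is *cheap* for $\mathsf S(x,L)$ if it stays in that strip and costs at most $L/4$. Let $Q(L,n)$ be the supremum over $s$ and $x$ of the probability that a cheap crossing exists. Fix $Q_0\in(0,1)$ so small that
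$$
\big(2\cdot12^{d-1}Q_0^{3/4}\big)^4\le Q_0/2 .
$$

We extract crossings by the following rule. Given a path from $\{t\le s\}$ to $\{t\ge s+n\}$, stop it just before its first vertex with $t\ge s+n$. The longest final portion contained in $\{s\le t<s+n\}$ is a crossing of $[s,s+n)$.

### 5.2 The four estimates

**Lemma 9.** *With probability tending to $1$ as $n\to\infty$, some crossing of $[0,n)$ stays in $\mathsf S(0,Cn^{2/3})$ and costs at most $Cn^{2/3}$.*

*Proof.* Take $v$ at bounded distance from $n\xi$, with $t(v)\ge n$. By (5.1), with probability tending to $1$, we have $|T(u,u')-\mu(u'-u)|\le Cn^{2/3}$ for all $u,u'$ in a ball around $0$ whose radius is a large multiple of $n$. The geodesic from $0$ to $v$ then stays in this ball. By (5.2), each of its vertices $u$ satisfies
$$
t(v)+Cn^{2/3}\ge T(0,u)+T(u,v)\ge t(v)+|y(u)|-Cn^{2/3}.
$$
Extract a crossing of $[0,n)$ from the geodesic. It is itself a geodesic, say from $u$ to $u'$, with $t(u'-u)\ge0$. So it costs at most $C|y(u'-u)|+Cn^{2/3}\le Cn^{2/3}$. ∎

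**Lemma 10.** *Fix $\varepsilon>0$ and $b\ge2$. Let $\mathsf B$ be the set of lattice points of $\mathsf S(x,L)$ with $|t-s|\le r_0$. With probability tending to $1$ as $L\to\infty$, uniformly in $s$ and $x$, the inequality $c(\gamma)\ge|\Delta y(\gamma)|-\varepsilon L$ holds for:*

1. *every path in $\mathsf S(x,L)$ of diameter at most $L^b$ that starts or ends in $\mathsf B$;*
2. *every path with both endpoints in $\mathsf B$.*

*Proof.* The set $\mathsf B$ has diameter $O(L)$. So part 2 follows from (5.1), (5.2) and a union bound. We prove part 1.

*Step 1: paths from the origin.* Fix $a\in\mathcal A$ and put $c^a=c-\langle a,\Delta y\rangle$. Since $a$ is a boundary point of $\Sigma'$, it maximizes $\langle\cdot,\nu\rangle$ over $\Sigma'$ for some $\nu$ with $\|\nu\|_1=1$. Put $y'=\langle\nu,y\rangle$, so that $|y'|\le L$ on $\mathsf S(0,L)$.

Let $\tilde\nu\in\mathbb R^d$ satisfy $t(\tilde\nu)=0$ and $y(\tilde\nu)=\nu$. The directional derivative of $\mu$ at $\xi$ is the support function of $\Sigma$. Hence, as $s\downarrow0$,
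$$
\mu(\xi+s\tilde\nu)=1+s\langle a,\nu\rangle+o(s).
$$
Fix $\eta>0$. Take a large multiple of a rational direction close to $\xi+s\tilde\nu$, with $s$ small. This gives $z\in\mathbb Z^d$ and a radius $r$ such that
$$
y'(z)>0,\qquad\mathbb E[c^a_r(0,z)]\le\eta\,y'(z).
$$
Here $c_r^a(u,u+z)$ is the least $c^a$-cost of a path from $u$ to $u+z$ that stays within distance $r$ of $u$.

Let $\mathsf V$ be the part of $\mathsf S(0,L)$ within distance $L^b$ of $0$. Let $\pi_L$ be the probability that some path from $0$ inside $\mathsf V$ has $c^a<-\varepsilon L$. Let $q$ be the endpoint of such a path, chosen from the weights in $\mathsf V$, and put $q=0$ if there is none. Define $k(v)$, $H(v)$, $U$ and $w_1$ as in Lemma 4, with $y'$ and $c_r^a$ in place of $y$ and $c^+$.

As before, $\mathbb E[H(v)]\le5\eta L$. The variable $H(v)$ is a sum of $O(L)$ terms with a bounded range of dependence and moments of all orders. So its centred moment of order $2k$ is at most $C_kL^k$. Since $\mathsf V$ has polynomially many points, taking $k$ large gives
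$$
\mathbb E\Big[\max_{v\in\mathsf V}H(v)\Big]\le5\eta L+o(L),\qquad\text{hence}\qquad\mathbb E[U]\le-\varepsilon\pi_LL+5\eta L+o(L).
$$

Iterate as in Lemma 4. The points $w_1,\dots,w_i$ depend on edges in $\{y'\le y'(w_i)-2L\}$. The variable $U_{i+1}$ uses edges in $\{y'\ge y'(w_i)-L-Cr\}$. So $\mathbb E[c^a(0,w_M)]\le M\,\mathbb E[U]$ for large $L$.

For fixed $L$, we have $\|w_M\|=O(M)$, with a deterministic constant. Also $c^a(0,v)\ge T(0,v)-\mu(v)$ for every $v$. By (5.1) and $T\ge0$, it follows that $\mathbb E[c^a(0,w_M)]\ge-o(M)$. Thus $\mathbb E[U]\ge0$. Since $\eta$ is arbitrary, $\pi_L\to0$.

*Step 2: other endpoints.* Fix a small $\varepsilon'>0$. Choose a bounded number of points $u_j$ such that every point of $\mathsf B$ is joined to one of them by a fixed path with at most $\varepsilon'L$ edges. By the exponential moment, with probability tending to $1$ all these paths have weight at most $C\varepsilon'L$.

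Let $\gamma$ start in $\mathsf B$ and violate the inequality. Extend it backwards to some $u_j$. If $\varepsilon'$ is small enough, the extended path lies in $\mathsf S(y(u_j),3L)$ and has diameter at most $(3L)^b$. By (5.2), it has $c^a<-\varepsilon L/2$ for some $a\in\mathcal A$. Step 1 shows that this has probability tending to $0$.

Paths that end in $\mathsf B$ are treated by reversing them and reflecting the lattice through $0$. This operation preserves both $c$ and $\Delta y$. ∎

**Lemma 11.** *We have $Q(L,L^{d+3})\to0$ as $L\to\infty$.*

*Proof.* Put $n=L^{d+3}$ and $\rho=L^{-d-3/2}$. A crossing in $\mathsf S(x,L)$ uses edges from a fixed set of $N\le CL^{2d+2}$ edges. Independently for each of them, with probability $\rho$, replace $\tau_e$ by $\min\{\tau_e,\tau'_e\}$, where $\tau_e'$ is an independent copy.

The new weight has density $1+\rho(1-2F)$ with respect to the old law. So the joint density has second moment $(1+\rho^2/3)^N$, which tends to $1$. Hence the total variation distance between the old and new fields tends to $0$.

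Choose $h'<h$ with $F(h)=(8d)^{-2}$ and $F(h')=F(h)/2$. Consider the self-avoiding paths with $k$ edges from a given point. The probability that one of them has at least $k/2$ original weights at most $h$ is bounded by $(2d)^k2^kF(h)^{k/2}=2^{-k}$. So, with probability tending to $1$, every self-avoiding crossing has at least $n/(4r_0)$ edges of weight larger than $h$.

If the original field has a cheap crossing, choose one, and make it self-avoiding by erasing loops. The replacement raises no weight. It lowers each weight larger than $h$ by at least $h-h'$ with probability at least $\rho F(h')$, independently. Since $\rho n=L^{3/2}$, the new cost of the crossing is below $-L$ with conditional probability tending to $1$.

By Lemma 10 and the total variation bound, the new field has a crossing of cost below $-L$ with probability tending to $0$. The lemma follows. ∎

**Lemma 12.** *For every integer $K\ge1$ there is $L_K$ such that, for $L\ge L_K$ and $r_0<n\le L^{d+3}$,*
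$$
Q(L,n)\le Q_0\quad\Longrightarrow\quad Q(KL,4Kn)\le Q_0 .
$$

*Proof.* Put $M=4K$ and $\Lambda=L/(100M)$. To lighten the notation, we consider crossings of $[0,Mn)$. Let $\mathcal E$ be the event that the conclusions of Lemma 10 hold for $\mathsf S(x,KL)$ at the times $0,n,\dots,Mn$, with $b=d+4$ and error $\Lambda$. Then $\mathbb P[\mathcal E^c]\le Q_0/2$ for $L\ge L_K$.

Suppose that $\mathcal E$ holds and that $\gamma$ is a cheap crossing of $[0,Mn)$. For $i<M-1$, extract from it a crossing $\gamma_i$ of $[in,(i+1)n)$ by the rule of Section 5.1. Let $\gamma_{M-1}$ be the longest final portion of $\gamma$ in the last slab. These crossings occur in order along $\gamma$.

The portion between $\gamma_{i-1}$ and $\gamma_i$ has both endpoints within $r_0$ of time $in$. By part 2 of Lemma 10, it costs at least $|\Delta y|-\Lambda$. By part 1, so does each $\gamma_i$, and so does each initial or final portion of $\gamma_i$.

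Define open pairs, $y_i$ and $j_i\in\mathbb Z^{d-1}$ as in Lemma 6. The argument given there shows that $c(\gamma_i)>L/4$ when $(i,j_i)$ is not open. The total error is now at most $2M\Lambda=L/50$. So again at most $K$ pairs are not open, and $\sum_i|y_{i+1}-y_i|\le KL/4+L/50$.

Each coordinate of the sequence $(j_i)$ therefore has at most $12^M$ possible values. Distinct slabs share no edge, so they are independent. Hence
$$
Q(KL,Mn)\le Q_0/2+\big(2\cdot12^{d-1}Q_0^{3/4}\big)^M\le Q_0 .
$$
∎

*Proof of Theorem 8.* Suppose that a vertex exists, and take $K=64$. By Lemma 11, there is $L\ge L_K$ such that $Q(L,n)\le Q_0$ for $n=L^{d+3}$. Since $256^jn\le(64^jL)^{d+3}$, Lemma 12 can be applied repeatedly. It gives
$$
Q(64^jL,256^jn)\le Q_0\qquad\text{for all }j\ge0 .
$$
But $256^{2/3}<64$, so Lemma 9 shows that these probabilities tend to $1$. This contradiction proves that there is no vertex.

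Every polytope has a vertex. A planar convex body with a unique supporting line at each boundary point has a $C^1$ boundary. ∎

**Remark.** For constant weights, the limit shape is an $\ell^1$ ball, and it is Lemma 11 that fails. For $d\ge3$, Theorem 8 does not exclude boundary points at which $\Sigma$ has dimension between $1$ and $d-2$. None of our results addresses strict convexity.
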